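\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\sd}{\mathbin{\triangle}}
\renewcommand{\le}{\leqslant}
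\renewcommand{\ge}{\geqslant}

\title[Stable irrationality of intersections of quadrics]{Stable irrationality of complete intersections of quadrics of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A general complete intersection of $r$ quadrics is rational once its dimension reaches $r(r+1)/2-1$. Nicaise and Ottem showed that for $r\ge 3$ a very general one is stably irrational in dimensions up to $r+1$. We prove stable irrationality in dimensions up to a constant multiple of $r^{\theta}$, where $\theta=2-\frac12\log_2 3>\frac65$. The main step is an identity that expresses the generic Pfister form of rank $N$ by means of $O(N^{1/\theta})$ quadratic substitutions. We also show that in this range all subvarieties of dimension at least $r$ have even degree, so that the integral Hodge conjecture fails whenever the dimension exceeds $2r$.
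\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The rationality problem for Fano complete intersections is one of the oldest questions of birational geometry. Most of the recent progress on it comes from the specialization method of Voisin (\cite{Voi15}) and Colliot-Th\'el\`ene and Pirutka (\cite{CTP16}), in the form given to it by Schreieder (\cite{Sch19}, \cite{Sch21}). In particular, Hotchkiss (\cite{Ho26}) and B\"ohning, Graf von Bothmer, Pirutka and Zhang (\cite{BBPZ26}) proved that a very general hypersurface of degree at least four is stably irrational in every positive dimension. For complete intersections in products of projective spaces see~\cite{LX26}.

Intersections of quadrics behave differently, because they become rational when the dimension grows. Let $X\subset\PP^{n+r}$ be a general complete intersection of $r\ge 2$ quadrics. If
\begin{equation}\label{eq:rational}
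n\ge \frac{r(r+1)}{2}-1,
\end{equation}
then $X$ contains a linear space of dimension $r-1$ (see~\cite{DM98}), and the projection from this space is birational. So for each $r$ there is a largest dimension in which a very general $X$ is stably irrational, and one would like to know how it grows with $r$.

For $r=3$ this dimension equals four. Indeed, smooth complex intersections of three quadrics in $\PP^6$ are irrational by~\cite{Be77}, and very general ones in $\PP^6$ and $\PP^7$ are stably irrational by~\cite{HT19} and~\cite{HPT18}. For arbitrary $r\ge 3$ Nicaise and Ottem (\cite{NO22}) proved stable irrationality in the range $n\le r+1$, that is, up to Fano index two. Ottem (\cite{Ot26}) added the case of six-dimensional intersections of four quadrics. All bounds that we have found in the literature are linear in $r$. We show that the true bound grows faster than $r^{6/5}$.

Put
$$
\theta=2-\tfrac12\log_2 3=1.2075\ldots
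$$

\begin{theorem}\label{theorem:intro}
Let $\kk$ be an uncountable algebraically closed field of characteristic different from $2$. Let $n\ge 4$ and $r$ be integers such that
$$
r\ge 22\, n^{1/\theta}.
$$
Then a very general complete intersection of $r$ quadrics in $\PP^{n+r}_{\kk}$ has no decomposition of the diagonal. In particular, it is neither stably rational nor retract rational. The same holds for complete intersections of any multidegree $(d_1,\ldots,d_r)$ with all $d_j\ge 2$.
\end{theorem}

Thus for large $r$ a very general intersection of $r$ quadrics is stably irrational whenever $4\le n\le r^{6/5}$. The theorem does not reach the quadratic bound~\eqref{eq:rational}, and because of the constant it says nothing new for small $r$.

The rationality construction recalled above needs a linear space on $X$. In the range of Theorem~\ref{theorem:intro} one can rule out all large subvarieties of odd degree.

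\begin{corollary}[{Corollary~\ref{corollary:even}}]\label{corollary:intro}
Let $n$ and $r$ be as in Theorem~\ref{theorem:intro}, and let $X\subset\PP^{n+r}_{\kk}$ be a very general complete intersection of $r$ quadrics. Then every subvariety of $X$ of dimension at least $r$ has even degree. If $\kk=\CC$ and $n>2r$, then the integral Hodge conjecture fails for $X$.
\end{corollary}

The obstruction that we use is due to Schreieder. It lives on an affine hypersurface
\begin{equation}\label{eq:intro}
\sum_{I} z^I y_I^2+f(z_1,\ldots,z_m)=0,
\end{equation}
where the $z^I$ are distinct squarefree monomials. Any hypersurface can be turned into an intersection of quadrics by introducing new variables for intermediate results. If this is done for~\eqref{eq:intro} term by term, then each variable $y_I$ costs at least one equation, and the resulting bound is linear. Our contribution is a cheaper way to do it. We collect many summands of~\eqref{eq:intro} into a single product of two expressions linear in $y$. This creates unwanted cross terms. However, all cross terms with the same monomial coefficient are removed by a single equation, no matter how many variables they involve, and we arrange that only few monomials occur. Aggregating products and then correcting the error is an idea from fast matrix multiplication, see~\cite{Pa80}. The combinatorics is close in spirit to coverings of dense graphs by induced matchings, where error-correcting codes appear as well, see~\cite{AMS13}.

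\medskip

Here is the plan of the paper. Section~\ref{section:specialization} contains the results that we quote. In Section~\ref{section:quadrics} we describe the hypersurfaces~\eqref{eq:intro} and their unramified classes. In Section~\ref{section:main} we introduce quadratic presentations of polynomials and state Theorem~\ref{theorem:main}, the algebraic statement behind Theorem~\ref{theorem:intro}. The identity needed for it is found in Section~\ref{section:blocks}, and the proof is completed in Section~\ref{section:proof}. In Section~\ref{section:degenerations} we pass from quadratic presentations to complete intersections and deduce Theorem~\ref{theorem:intro}. Section~\ref{section:degrees} deals with degrees of subvarieties. We finish with examples in Section~\ref{section:examples} and with open questions in Section~\ref{section:discussion}.

\medskip

{\bf Notation and conventions.} The field $\kk$ is always as in Theorem~\ref{theorem:intro}. A very general member of a family is one that corresponds to a point outside a countable union of proper closed subsets of the base. We write $[a,b]$ for the set of integers $i$ with $a\le i\le b$, and $A\sd B$ for the symmetric difference of two sets. For $I\subset[1,m]$ we put $z^I=\prod_{i\in I}z_i$. Cohomology of a field means Galois cohomology.

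\section{Unramified cohomology and specialization}
\label{section:specialization}

This section is a short reminder; a detailed account can be found in~\cite{Sch19}.

A proper variety $X$ over an algebraically closed field has a \emph{decomposition of the diagonal} if
$$
[\Delta_X]=[X\times \zeta]+[\Gamma]\in\CH_{\dim X}(X\times X),
$$
where $\zeta$ is a zero-cycle on $X$ and the support of $\Gamma$ does not dominate the first factor. Equivalently, if $F$ is the function field of $X$, then the class of the diagonal point in $\CH_0(X_F)$ comes from $\CH_0(X)$. This property does not change under extensions of algebraically closed fields. Smooth projective varieties that are stably rational, or just retract rational, have it.

\begin{lemma}[{\cite[Lemma~2.4]{Sch19}, see also~\cite[Lemma~2.2]{BBPZ26}}]\label{lemma:birational}
If a smooth proper variety has a decomposition of the diagonal, then so does every proper variety birational to it.
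\end{lemma}

Let $L$ be a field containing $\kk$. For $a_1,\ldots,a_m\in L^*$ one has the symbol
$$
(a_1,\ldots,a_m)\in H^m(L,\ZZ/2)
$$
and the Pfister form $\langle 1,a_1\rangle\otimes\ldots\otimes\langle 1,a_m\rangle$. Signs do not matter here, because $-1$ is a square in $\kk$.

\begin{theorem}[{\cite{EL72}, \cite{Voe03}; see~\cite[Theorem~2.3]{Ho26}}]\label{theorem:Pfister}
The symbol $(a_1,\ldots,a_m)$ vanishes if and only if the corresponding Pfister form is isotropic over $L$.
\end{theorem}

A class in $H^m(L,\ZZ/2)$ is \emph{unramified} if its residue vanishes at every discrete valuation of $L$ that is trivial on $\kk$. We will use Schreieder's specialization theorem (\cite[Proposition~3.1]{Sch19}, \cite[Proposition~6.1]{Sch21}) in the following form.

\begin{theorem}[{see~\cite[Theorem~2.1]{BBPZ26}}]\label{theorem:specialization}
Let $R$ be a discrete valuation ring with residue field $\kk$. Let $\cX$ be a proper flat $R$-scheme with integral geometric generic fiber and with special fiber $\cX_0$. Let $Y$ be an irreducible component of the reduction of $\cX_0$, such that $\cX_0$ is reduced at the generic point of $Y$. Let $Y\to S$ be a surjective morphism to a proper variety of dimension $m\ge 1$, whose generic fiber is a smooth projective quadric $Q$ over $K=\kk(S)$. Suppose that there are a smooth integral closed subvariety $D\subset Q$ and a class $\alpha\in H^m(K,\ZZ/2)$ such that
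\begin{itemize}
\item[(i)] the class $\alpha_{K(Q)}$ is non-zero and unramified;
\item[(ii)] the class $\alpha_{K(D)}$ is zero;
\item[(iii)] the generic fiber of $Y\cap\Sing(\cX_0)$ over $S$ is contained in $D$.
\end{itemize}
Then the geometric generic fiber of $\cX$ has no decomposition of the diagonal.
\end{theorem}

\section{Quadrics over rational function fields}
\label{section:quadrics}

Now we fix the quadrics to which Theorem~\ref{theorem:specialization} will be applied. They are a variant of those in~\cite{Sch19}, with the last coefficient chosen in the manner of~\cite[\S3]{BBPZ26}. The arguments also follow these papers, and we include them for completeness.

Let $m\ge 2$. Put
$$
K=\kk(z_1,\ldots,z_m),\qquad \alpha=(z_1,\ldots,z_m)\in H^m(K,\ZZ/2).
$$
The Pfister form of $\alpha$ is
$$
\Pi=\sum_{I\subset[1,m]}z^Iy_I^2.
$$
Choose an element $s\in\kk$ transcendental over the prime field, and put
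$$
h=\prod_{i\in[1,m]}(1+z_i),\qquad f=h^2-s\,z^{[1,m]}.
$$

\begin{definition}
A collection $\cE$ of subsets of $[1,m]$ is \emph{admissible} if it contains $[1,m]$, does not contain $\varnothing$, and has at least three elements. For such a collection we put
$$
P_{\cE}=\sum_{I\in\cE}z^Iy_I^2+f.
$$
\end{definition}

Thus $P_{\cE}$ is a polynomial in $m+|\cE|$ variables, and $|\cE|$ can be any number from $[3,2^m-1]$. Let $Q\subset\PP^{|\cE|}_K$ be the quadric
\begin{equation}\label{eq:Q}
\sum_{I\in\cE}z^Iy_I^2+fy_0^2=0,
\end{equation}
and let $D\subset Q$ be its section by the hyperplane $y_0=0$. Both $Q$ and $D$ are smooth and geometrically integral.

\begin{lemma}\label{lemma:unramified}
The class $\alpha_{K(D)}$ is zero, and the class $\alpha_{K(Q)}$ is unramified.
\end{lemma}

\begin{proof}
The quadric $D$ is given by a subform of $\Pi$, so the first assertion follows from Theorem~\ref{theorem:Pfister}.

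Let $v$ be a discrete valuation of $K(Q)$ trivial on $\kk$, and let $L$ be the completion. If $v(z_i)=0$ for all $i$, then $\alpha$ has no residue at $v$. So assume that $v(z_i)\ne 0$ for some $i$. It is enough to show that $\alpha_L=0$.

If $v(1+z_j)>0$ for some $j$, then $z_j$ is a square in $L$ by Hensel's lemma, and we are done. Otherwise one has $v(1+z_j)=\min\{0,v(z_j)\}$ for all $j$. Hence
$$
v\left(\frac{z^{[1,m]}}{h^2}\right)=\sum_{j\in[1,m]}|v(z_j)|>0,
$$
and $f$ is a square in $L$. Since $\varnothing\notin\cE$, the form~\eqref{eq:Q} is isomorphic over $L$ to a subform of $\Pi$. It is isotropic over $L$ because $L$ contains $K(Q)$. By Theorem~\ref{theorem:Pfister} we get $\alpha_L=0$.
\end{proof}

\begin{lemma}\label{lemma:nonzero}
The class $\alpha_{K(Q)}$ is non-zero.
\end{lemma}

\begin{proof}
Choose a valuation $v$ of $\kk$, not necessarily discrete, which is trivial on the prime field and satisfies $v(s)<0$. Let $\kappa$ be its residue field. The Gauss extension of $v$ to $K$ has residue field $\kappa(z_1,\ldots,z_m)$. Let $L$ be the henselization of $K$; it has the same residue field.

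The form $\Pi$ is anisotropic over $\kappa(z_1,\ldots,z_m)$. Indeed, if the $y_I$ are polynomials, then the lexicographically leading monomials of the non-zero terms $z^Iy_I^2$ have distinct exponents modulo~$2$, and cannot cancel. It follows that $\Pi$ is anisotropic over $L$.

On the other hand, the element
$$
-\frac{f}{z^{[1,m]}}=s\left(1-\frac{h^2}{s\,z^{[1,m]}}\right)
$$
is a square in $L$. Since $[1,m]\in\cE$, the quadric $Q$ has an $L$-point, and the extension $L\subset L(Q)$ is purely transcendental. Therefore $\Pi$ is anisotropic over $L(Q)$, and thus over $K(Q)$. It remains to apply Theorem~\ref{theorem:Pfister}.
\end{proof}

\section{Main theorem}
\label{section:main}

We measure the complexity of a polynomial by the number of quadratic substitutions needed to obtain it.

\begin{definition}\label{definition:presentation}
Let $P\in\kk[x_1,\ldots,x_p]$. A \emph{quadratic presentation of $P$ of length~$r$} is a sequence of polynomials
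$$
q_j\in\kk[x_1,\ldots,x_p,u_1,\ldots,u_{j-1}],\quad j\in[1,r],
$$
of degree at most $2$, such that the substitutions $u_{r-1}=q_{r-1},\ldots,u_1=q_1$, performed in this order, turn $q_r$ into $P$.
\end{definition}

In other words, in one \emph{step} we may compute any polynomial of degree at most $2$ in the initial variables and in the results of the previous steps. There is no restriction on the number of its terms. Note that the length of a presentation can always be increased by inserting idle steps.

\begin{theorem}\label{theorem:main}
Let $k\ge 1$ and $l\ge 0$ be integers such that $m=k+l\ge 2$ and
\begin{equation}\label{eq:kl}
4^l\le\left(\frac43\right)^k.
\end{equation}
Then for every admissible collection $\cE$ of subsets of $[1,m]$ the polynomial $P_{\cE}$ has a quadratic presentation of length at most $6\cdot 2^k$.
\end{theorem}

Inequality~\eqref{eq:kl} is equivalent to $m\le\theta k$. So the number of variables of $P_{\cE}$ can be of order $2^{\theta k}$, while the number of steps is of order $2^k$. We prove Theorem~\ref{theorem:main} in the next two sections.

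\section{Blocks and cross terms}
\label{section:blocks}

In this section we split the $2^m$ summands of $\Pi$ into $2^k$ blocks of size $2^l$, and replace each block by one product. The letter $G$ will always stand for a subset of $[1,k]$, and the letters $J$ and $J'$ for subsets of $[k+1,m]$.

By a \emph{code} we mean a choice of a subset $C_J\subset[1,k]$ for each $J$. Given a code, put
$$
A(G,J)=(G\setminus C_J)\cup J,\qquad B(G,J)=C_J\setminus G.
$$
The sets $A(G,J)$ and $B(G,J')$ are disjoint for all $J$ and $J'$. For $J=J'$ their union is
$$
I(G,J)=(G\sd C_J)\cup J.
$$
The set $I(G,J)$ determines first $J$ and then $G$. Hence every subset of $[1,m]$ has the form $I(G,J)$ for a unique pair $(G,J)$. The \emph{block} of $G$ consists of the sets $I(G,J)$ with $J$ arbitrary. We associate with it the polynomials
$$
L_G=\sum_J z^{A(G,J)}\,y_{I(G,J)},\qquad M_G=\sum_J z^{B(G,J)}\,y_{I(G,J)}.
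$$

Let $\cA$ be the collection of all sets $A(G,J)$, and let $\cT$ be the collection of all sets
$$
A(G,J)\cup B(G,J'),\quad J\ne J'.
$$
In both collections we count each set once, regardless of the number of ways in which it arises.

\begin{lemma}\label{lemma:identity}
There are quadratic forms $R_T$, $T\in\cT$, in the variables $y_I$ with integer coefficients such that
\begin{equation}\label{eq:identity}
\sum_{I\subset[1,m]}z^Iy_I^2=\sum_G L_GM_G-\sum_{T\in\cT}z^TR_T.
\end{equation}
\end{lemma}

\begin{proof}
Since $A(G,J)$ and $B(G,J')$ are disjoint, one has
$$
\sum_G L_GM_G=\sum_{G,J,J'}z^{A(G,J)\cup B(G,J')}\,y_{I(G,J)}\,y_{I(G,J')}.
$$
The terms with $J=J'$ add up to the left hand side of~\eqref{eq:identity}. So we can take for $R_T$ the sum of the products $y_{I(G,J)}y_{I(G,J')}$ over all triples $(G,J,J')$ with $J\ne J'$ and $A(G,J)\cup B(G,J')=T$.
\end{proof}

The point of the construction is that the coefficient of a cross term remembers only a part of $G$.

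\begin{lemma}\label{lemma:count}
For every code one has
$$
|\cA|=\sum_J 2^{k-|C_J|},\qquad |\cT|\le\sum_{J\ne J'}2^{k-|C_J\sd C_{J'}|},
$$
where the second sum is taken over ordered pairs.
\end{lemma}

\begin{proof}
For a fixed $J$ the set $G\setminus C_J$ runs through all subsets of $[1,k]\setminus C_J$. This gives the first formula.

Now fix $J$ and $J'$, and consider the set
$$
T=A(G,J)\cup B(G,J')=(G\setminus C_J)\cup(C_{J'}\setminus G)\cup J.
$$
An element of $C_J\setminus C_{J'}$ never belongs to $T$. An element of $C_{J'}\setminus C_J$ always does: it lies in $G\setminus C_J$ if it is contained in $G$, and in $C_{J'}\setminus G$ otherwise. Also, $T\cap[k+1,m]=J$. Thus $T$ is determined by its intersection with $[1,k]\setminus(C_J\sd C_{J'})$, and takes at most $2^{k-|C_J\sd C_{J'}|}$ values as $G$ varies.
\end{proof}

A good code is found by the usual averaging argument of coding theory.

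\begin{lemma}\label{lemma:code}
There is a code such that
$$
|\cA|+|\cT|\le 4^l\left(\frac32\right)^k.
$$
\end{lemma}

\begin{proof}
Choose the sets $C_J$ independently and uniformly at random. Then each of the sets $C_J$, as well as each of the sets $C_J\sd C_{J'}$ with $J\ne J'$, is uniformly distributed. For a uniformly distributed $C\subset[1,k]$ the expectation of $2^{k-|C|}$ is
$$
2^{-k}\sum_{i\in[0,k]}\binom{k}{i}2^{k-i}=\left(\frac32\right)^k.
$$
The two sums in Lemma~\ref{lemma:count} have $2^l+2^l(2^l-1)=4^l$ terms in total. So the expectation of $|\cA|+|\cT|$ does not exceed $4^l(3/2)^k$.
\end{proof}

\section{Proof of the main theorem}
\label{section:proof}

It remains to count the steps needed to evaluate the right hand side of~\eqref{eq:identity}.

\begin{lemma}\label{lemma:length}
For every code and every admissible collection $\cE$ the polynomial $P_{\cE}$ has a quadratic presentation of length at most
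$$
3\cdot 2^k+2^l-m+|\cA|+2|\cT|.
$$
\end{lemma}

\begin{proof}
Put $y_I=0$ for $I\notin\cE$ in the polynomials $L_G$, $M_G$ and $R_T$. We perform the following steps.

\begin{itemize}
\item[(i)] Compute all monomials $z^I$ with $|I|\ge 2$ such that $I\subset[1,k]$ or $I\subset[k+1,m]$, in the order of increasing degree. This takes
$$
(2^k-k-1)+(2^l-l-1)=2^k+2^l-m-2
$$
steps.

\item[(ii)] Compute the monomials $z^T$ for $T\in\cA\cup\cT$ as products of $z^{T\cap[1,k]}$ and $z^{T\cap[k+1,m]}$. This takes at most $|\cA|+|\cT|$ steps.

\item[(iii)] Compute the quadratic forms $R_T$. This takes $|\cT|$ steps.

\item[(iv)] Compute $L_G$ and $M_G$ for all $G$. The monomials $z^{A(G,J)}$ are available by~(ii). The monomials $z^{B(G,J)}$ are available by~(i), since $B(G,J)\subset[1,k]$. So each of these polynomials needs one step, which gives $2\cdot 2^k$ steps.

\item[(v)] Compute
$$
h=\Big(\sum_G z^G\Big)\cdot\Big(\sum_J z^J\Big)
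$$
in one step.

\item[(vi)] By Lemma~\ref{lemma:identity} one has
$$
P_{\cE}=\sum_G L_G\cdot M_G-\sum_{T\in\cT}z^T\cdot R_T+h\cdot h-s\,z^{[1,k]}\cdot z^{[k+1,m]}.
$$
This is the last step.
\end{itemize}
Adding up these numbers, we obtain the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Take a code provided by Lemma~\ref{lemma:code}. By~\eqref{eq:kl} one has $|\cA|+|\cT|\le 2^k$ and $2^l\le 2^k$. Hence the length in Lemma~\ref{lemma:length} is at most
$$
3\cdot 2^k+2^k+2\cdot 2^k=6\cdot 2^k.\qedhere
$$
\end{proof}

\section{Degenerations}
\label{section:degenerations}

A quadratic presentation of $P_{\cE}$ identifies the affine hypersurface $P_{\cE}=0$ with an affine intersection of quadrics. We have no control of the latter at infinity, but Theorem~\ref{theorem:specialization} does not need it. As in~\cite[\S4]{BBPZ26}, we compactify the family in a way adapted to the quadric bundle, and return to the smooth model by Lemma~\ref{lemma:birational}.

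\begin{proposition}\label{proposition:degeneration}
Let $\cE$ be an admissible collection of subsets of $[1,m]$, and put $n=m+|\cE|-1$. Suppose that $P_{\cE}$ has a quadratic presentation of length $r$. Then for any $d_1,\ldots,d_r\ge 2$ a very general complete intersection of multidegree $(d_1,\ldots,d_r)$ in $\PP^{n+r}_{\kk}$ has no decomposition of the diagonal.
\end{proposition}

\begin{proof}
Call a complete intersection of this multidegree over an algebraically closed field \emph{generic} if all coefficients of its equations are algebraically independent over the prime field. It is then smooth and integral. A very general complete intersection over $\kk$ is generic. In a given characteristic all generic complete intersections are obtained from a single one by extensions of algebraically closed fields. Thus it is enough to find one of them that has no decomposition of the diagonal.

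Let $q_1,\ldots,q_r$ be the presentation. Consider the space $\Aff^{n+r}$ with coordinates
$$
z_i,\ i\in[1,m],\qquad y_I,\ I\in\cE,\qquad u_j,\ j\in[1,r-1].
$$
Put $F_j=u_j-q_j$ for $j\in[1,r-1]$, and put $F_r=q_r$. Choose polynomials $g_j$ of degree $d_j$ on $\Aff^{n+r}$ such that all their coefficients are algebraically independent over the subfield of $\kk$ generated by the coefficients of $q_1,\ldots,q_r$. Put $R=\kk[t]_{(t)}$, and define $\cU\subset\Aff^{n+r}_R$ by the equations
$$
F_j+t g_j=0,\quad j\in[1,r].
$$
Since $\deg F_j\le 2\le d_j$, the geometric generic fiber of $\cU$ is a dense open subset of a generic complete intersection $X'$ over $\overline{\kk(t)}$.

The map
$$
(z,y,u_1,\ldots,u_{r-1})\mapsto(z,y,F_1,\ldots,F_{r-1})
$$
is a triangular automorphism of $\Aff^{n+r}$. Composing it with the standard embeddings of affine spaces, we get an open embedding
\begin{equation}\label{eq:embedding}
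\Aff^{n+r}\hookrightarrow\PP^m\times\PP^{|\cE|}\times\PP^{r-1}.
\end{equation}
By Definition~\ref{definition:presentation} it identifies the special fiber $\cU_0$, as a scheme, with
$$
\{P_{\cE}=0\}\times\{0\}\subset\Aff^m\times\Aff^{|\cE|}\times\Aff^{r-1}.
$$
Let $\cX$ be the closure of the generic fiber of $\cU$ in the product~\eqref{eq:embedding} taken over $R$. Then $\cX$ is proper and flat over $R$, and its geometric generic fiber is integral and birational to $X'$.

Let $U\subset\cU_0$ be the open subset where $z^{[1,m]}f\ne 0$. It is a family of smooth irreducible affine quadrics over an open subset of $\Aff^m$, so it is irreducible. At a point of $U$ some coordinate $y_I$ is non-zero, and then
$$
\frac{\partial P_{\cE}}{\partial y_I}=2z^Iy_I\ne 0.
$$
Hence the Jacobian matrix of $F_1,\ldots,F_r$ has rank $r$ along $U$. This means that $\cU$ is smooth, and in particular flat, over $R$ at the points of $U$. Therefore $\cX$ and $\cU$ coincide in a neighborhood of $U$, and $U$ is a smooth open subscheme of $\cX_0$.

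Let $Y$ be the closure of $U$. It is an irreducible component of the reduction of $\cX_0$, and $\cX_0$ is reduced at its generic point. The projection $Y\to\PP^m$ is surjective. Since $Y$ lies in $\PP^m\times\PP^{|\cE|}\times\{0\}$, the generic fiber of this projection is the quadric $Q$ given by~\eqref{eq:Q}. All points of $Q\setminus D$ belong to $U$, so condition~(iii) of Theorem~\ref{theorem:specialization} holds. Conditions~(i) and~(ii) hold by Lemmas~\ref{lemma:unramified} and~\ref{lemma:nonzero}. We conclude that the geometric generic fiber of $\cX$ has no decomposition of the diagonal. By Lemma~\ref{lemma:birational} the same is true for $X'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:intro}]
Let $m\ge 2$ be the smallest integer such that
$$
n\le 2^m+m-2.
$$
If $m=2$, then $n=4$. If $m\ge 3$, then $n\ge 2^{m-1}+m-2$. In both cases one has $n\ge m+2$ and $2^m\le 2n$. In particular, $n-m+1\in[3,2^m-1]$, so there is an admissible collection $\cE$ with $n=m+|\cE|-1$.

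Put $k=\lceil m/\theta\rceil$ and $l=m-k$. Then $k\ge 1$, $l\ge 0$, and $m\le\theta k$, that is, inequality~\eqref{eq:kl} holds. By Theorem~\ref{theorem:main} the polynomial $P_{\cE}$ has a quadratic presentation of length at most
$$
6\cdot 2^k<12\cdot 2^{m/\theta}\le 12\cdot(2n)^{1/\theta}<22\,n^{1/\theta}\le r;
$$
here we used that $2^{1/\theta}<2^{5/6}<1.8$. After inserting idle steps we may assume that the length equals $r$. Now the assertion follows from Proposition~\ref{proposition:degeneration}.
\end{proof}

\section{Degrees of subvarieties}
\label{section:degrees}

In this section we apply Theorem~\ref{theorem:intro} to algebraic cycles. The link is given by a version of Roitman's classical argument with lines, cf.~\cite{CL17}.

\begin{lemma}\label{lemma:Roitman}
Let $X\subset\PP^{n+r}_{\kk}$ be a smooth complete intersection of $r$ quadrics with $n\ge r$. Put $F=\kk(X)$, and let $x\in X(F)$ be the diagonal point. Then for every subvariety $Z\subset X$ of dimension $r$ the class $\deg(Z)\cdot[x]\in\CH_0(X_F)$ comes from $\CH_0(X)$.
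\end{lemma}

\begin{proof}
The embedded tangent space $\Lambda$ to $X_F$ at $x$ is an intersection of $r$ hyperplanes. Since $X$ is cut out by quadrics, $X_F\cap\Lambda$ is a cone with vertex $x$. So every zero-cycle supported on this cone is rationally equivalent to a multiple of $x$.

Intersect $Z_F$ successively with the $r$ hyperplanes, as in~\cite[\S2.3]{Fu98}. We get a zero-cycle of degree $\deg(Z)$ supported on $Z_F\cap\Lambda$, whose class in $\CH_0(X_F)$ is $c_1(\mathcal{O}(1))^r\cap[Z_F]$. This class comes from $\CH_0(X)$, and by the previous paragraph it equals $\deg(Z)\cdot[x]$.
\end{proof}

\begin{corollary}\label{corollary:even}
Suppose that $n\ge 4$ and $r\ge 22\,n^{1/\theta}$. Let $X\subset\PP^{n+r}_{\kk}$ be a very general complete intersection of $r$ quadrics. Then every subvariety of $X$ of dimension at least $r$ has even degree. If $\kk=\CC$, then for every $i$ with $r\le i<n/2$ the group $H_{2i}(X,\ZZ)$ is generated by a Hodge class that is not algebraic.
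\end{corollary}

\begin{proof}
Suppose that $X$ contains a subvariety of odd degree and of dimension at least $r$. Cutting it by hyperplanes and taking a suitable component, we may assume that its dimension is exactly $r$. On the other hand, a general $r$-dimensional linear section of $X$ has degree $2^r$. The two degrees are coprime, so by Lemma~\ref{lemma:Roitman} the class of the diagonal point comes from $\CH_0(X)$. This contradicts Theorem~\ref{theorem:intro}.

If $\kk=\CC$ and $2i<n$, then by the Lefschetz theorem $H_{2i}(X,\ZZ)$ is an infinite cyclic group generated by a class of degree $1$. It is a Hodge class, because its multiple is the class of a linear section. For $i\ge r$ it is not algebraic by the first assertion.
\end{proof}

\section{Examples}
\label{section:examples}

Lemma~\ref{lemma:length} applies to any code, and explicit codes give explicit degenerations.

\begin{example}
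This is the smallest case in which two blocks share their correction terms. Let $k=l=1$, $C_{\varnothing}=\varnothing$ and $C_{\{2\}}=\{1\}$. Then~\eqref{eq:identity} reads
\begin{multline*}
y_{\varnothing}^2+z_1y_1^2+z_2y_2^2+z_1z_2y_{12}^2
=(y_{\varnothing}+z_2y_{12})(y_{\varnothing}+z_1y_{12})\\
+(z_1y_1+z_2y_2)(y_1+y_2)-(z_1+z_2)(y_{\varnothing}y_{12}+y_1y_2).
\end{multline*}
\end{example}

\begin{example}
Let $k=2^l-1$. Identify $[1,k]$ with the set of non-zero vectors of $\mathbb{F}_2^l$, and identify the sets $J$ with linear functions on $\mathbb{F}_2^l$. Let $C_J$ be the support of the function $J$; this is the simplex code. Then $|C_J\sd C_{J'}|=2^{l-1}$ for $J\ne J'$, and Lemma~\ref{lemma:count} gives
$$
|\cA|=2^k+(2^l-1)\cdot 2^{(k-1)/2},\qquad |\cT|\le 2^l(2^l-1)\cdot 2^{(k-1)/2}.
$$
For $l=4$ the bound of Lemma~\ref{lemma:length} is at most $194429$. By Proposition~\ref{proposition:degeneration}, a very general intersection of $194429$ quadrics of dimension $2^{19}+17=524305$ is stably irrational. For $l=5$ we get the same for $2^{33}+2^{26}$ quadrics in dimension $2^{36}+34$.
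\end{example}

\section{Discussion}
\label{section:discussion}

For $r\ge 3$ denote by $\nu(r)$ the largest dimension in which a very general complex complete intersection of $r$ quadrics is stably irrational. For large $r$, Theorem~\ref{theorem:intro} and inequality~\eqref{eq:rational} give
$$
\left\lfloor\left(\frac{r}{22}\right)^{\theta}\right\rfloor\le\nu(r)\le\frac{r(r+1)}{2}-2.
$$
The upper bound is attained for $r=3$.

\begin{question}
Does $\nu(r)$ grow quadratically?
\end{question}

Proposition~\ref{proposition:degeneration} turns any shorter presentation of the polynomials $P_{\cE}$ into a better lower bound for $\nu(r)$. We do not claim that the exponent in Theorem~\ref{theorem:main} is optimal.

\begin{problem}
Find the growth rate of the minimal length of a quadratic presentation of the polynomial $\sum_{I\subset[1,m]}z^Iy_I^2$.
\end{problem}

A very general intersection of $r$ quadrics contains no linear space of dimension $r-1$ when $n<r(r+1)/2-1$. In view of Corollary~\ref{corollary:even} it is natural to ask the following.

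\begin{question}
Is there a constant $c>0$ such that for large $r$ and $n\le cr^2$ all $r$-dimensional subvarieties of a very general intersection of $r$ quadrics in $\PP^{n+r}$ have even degree?
\end{question}

\end{document}
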